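\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\TT}{\mathbb T}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\rU}{\mathrm U}
\newcommand{\rO}{\mathrm O}
\newcommand{\Ell}{\operatorname{Ell}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\veps}{\varepsilon}

\title{The reduced C$^*$-algebra of $\rU_2^+$\\ and the classification of reduced free products}
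\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the universal quantum group $\rU_2^+$ has the same reduced C$^*$-algebra as the free group $\FF_2$. The proof rests on a classification of reduced free products of nuclear C$^*$-algebras by K-theory and trace. It follows that free groups are not C$^*$-superrigid, and that the reduced C$^*$-algebra of a group or quantum group does not determine its $\ell^2$-Betti numbers.
\end{abstract}

\section{Introduction}

The duals of Wang's free unitary quantum groups $\rU_n^+$ \cite{Wan} are the quantum analogues of free groups, and they resemble one free group in particular. Bichon, Kyed and Raum \cite{BKR} showed that for every $n\geq2$ the $\ell^2$-Betti numbers of $\hat\rU_n^+$ are those of $\FF_2$. Vergnioux and Voigt \cite{VV} showed that the reduced C$^*$-algebra $C_r(\rU_n^+)$ has the K-theory of $C_r^*(\FF_2)$. For $n=2$, Banica \cite{Ban} proved that the von Neumann algebra of $\rU_2^+$ is the free group factor $L(\FF_2)$.

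One would like to know whether these coincidences come from an isomorphism of C$^*$-algebras. There is reason for doubt. The Hopf algebra of $\rU_n^+$ has cohomological dimension three \cite{Bic}, and $C_r(\rU_2^+)$ is assembled from copies of $C(\mathrm{SO}(3))$, whose top-dimensional class contributes to $K_1$. Banica's argument discards this topology, because all separable diffuse abelian von Neumann algebras are isomorphic. We show that the C$^*$-algebra forgets it too.

\begin{introtheorem}\label{thm:A}
There is an isomorphism $C_r(\rU_2^+)\cong C_r^*(\FF_2)$.
\end{introtheorem}

The main ingredient is a classification theorem for a class of non-nuclear C$^*$-algebras. For a unital C$^*$-algebra $X$ with a distinguished trace $\tau$, put
\[
\Ell(X)=\big(K_0(X),\,[1],\,\tau_*\colon K_0(X)\to\mathbb R,\,K_1(X)\big).
\]

\begin{introtheorem}\label{thm:B}
Let $X=A_1*\dots*A_r$ and $X'=B_1*\dots*B_s$ be reduced free products of separable unital nuclear C$^*$-algebras satisfying the UCT, taken with respect to faithful tracial states. Assume that in each product at least two factors contain a Haar unitary. Then $X\cong X'$ if and only if $\Ell(X)\cong\Ell(X')$.
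\end{introtheorem}

The invariant can be read off from the factors, see \eqref{eq:K}. For example, $C(S^3)*C(\TT)\cong C_r^*(\FF_2)$.

The closest earlier results concern free factors with the K-theory of $\CC$. Hirshberg and Phillips \cite{HP} proved that infinite reduced free products absorb algebras such as $C([0,1])$ and the Jiang--Su algebra $\cZ$. Building on OpenAI's isomorphism of the free group factors \cite{OAI}, Shlyakhtenko \cite{Shl} proved that finite free products absorb semicircular systems, and that $\cZ*\cZ$ is the C$^*$-algebra of a semicircular pair. His absorption theorem reduces our task to a classification up to free product with a semicircular system, which we carry out for arbitrary K-theory and without restriction on dimension.

Pimsner and Voiculescu \cite{PV} showed that $C_r^*(\FF_n)$ remembers $n$. A group is C$^*$-superrigid if its reduced C$^*$-algebra determines it among all groups. To our knowledge it was open whether non-abelian free groups have this property. Let $\mathrm{BS}(1,2)=\langle a,t\mid tat^{-1}=a^2\rangle$.

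\begin{introcorollary}\label{cor:C}
For $n\geq2$ we have $C_r^*(\FF_n)\cong C_r^*(\mathrm{BS}(1,2)*\FF_{n-1})$. In particular, $\FF_n$ is not C$^*$-superrigid.
\end{introcorollary}

It is observed in \cite{Shl} that the $L^2$-Betti numbers of tracial $*$-algebras are not invariants of their C$^*$-completions. The same happens for groups, and for each universal quantum group.

\begin{introcorollary}\label{cor:D}
For all integers $n\geq2$ and $b\geq1$ there is a compact quantum group $\GG$ of Kac type with $C_r(\GG)\cong C_r(\rU_n^+)$ and $\beta_1^{(2)}(\hat\GG)=b$. For $n=2$ one can take $\hat\GG$ to be a torsion-free group.
\end{introcorollary}

Our proof uses the classification of embeddings due to Carri\'on, Gabe, Schafhauser, Tikuisis and White \cite{CGSTW}. Their theorem needs a $\cZ$-stable codomain, which our free products are not. We therefore construct copies of $\cZ$ in an ultrapower that commute with a prescribed nuclear subalgebra, and use them to carry unitaries from $C\otimes\cZ$ back to a free product $C$. These unitaries are then turned into automorphisms of $C$. The method needs amenable building blocks, and we do not decide whether Theorem~\ref{thm:A} holds for $\rU_n^+$ with $n\geq3$.

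\section{Preliminaries}

We fix notation and state the results we import.

\begin{description}
\item[Tracial algebras.]
A \emph{tracial algebra} is a separable unital C$^*$-algebra with a distinguished faithful tracial state $\tau$. Subalgebras and homomorphisms are unital, and embeddings of tracial algebras preserve $\tau$. The symbol $*$ denotes the reduced free product. It is again a tracial algebra \cite{Dy1}, so free subalgebras generate their free product, and it preserves exactness \cite{Dy2}. A unitary $w$ is \emph{Haar} if $\tau(w^m)=0$ for $m\neq0$. If $X_1$ and $X_2$ contain Haar unitaries, then $X_1*X_2$ is simple, with a unique trace and stable rank one \cite{Avi,DHR}. In particular, its projections are determined up to unitary conjugacy by their $K_0$-classes, and its unitary group is connected if $K_1$ vanishes.

\item[Semicircular systems.]
Let $\cS=C^*(s_1,s_2,\dots)$ be generated by a free semicircular family, with the evident subalgebras $\cS_{\leq m}$ and $\cS_{>m}$. Since $\cS\cong\cS*\cS$, the previous item applies to every $X*\cS$. A self-adjoint element $k$ is \emph{uniform} if its spectrum is $[-\pi,\pi]$ and its distribution is normalised Lebesgue measure. Then $e^{ik}$ is Haar. Each $C^*(s_j)$ is generated by a uniform element.

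\item[Amalgamation.]
Freeness over a subalgebra is understood in the von Neumann completions. For $B\subset R\subset X$ and $B\subset N$ one has
\begin{equation}\label{eq:trans}
X*_R(R*_BN)=X*_BN .
\end{equation}
Together with Voiculescu's matrix model $M_n*\cS\cong M_n(\cS)$ \cite{VDN}, this gives an isomorphism
\begin{equation}\label{eq:matrix}
M_n(X)*\cS\cong M_n(X*\cS)
\end{equation}
that is the identity on $M_n(X)$.

\item[K-theory.]
By \cite{FG}, the inclusions of the factors induce isomorphisms
\begin{equation}\label{eq:K}
K_0(X_1*X_2)=\frac{K_0(X_1)\oplus K_0(X_2)}{\ZZ\,([1],-[1])},\qquad K_1(X_1*X_2)=K_1(X_1)\oplus K_1(X_2).
\end{equation}
Hence $\Ell(X*\cS)=\Ell(X)$.

\item[Toeplitz algebras.]
For a tracial algebra $Y$, let $\cT_Y$ be the universal C$^*$-algebra generated by $Y$ and elements $\ell_1,\ell_2,\dots$ with
\begin{equation}\label{eq:toep}
\ell_i^*\,y\,\ell_j=\delta_{ij}\tau(y)1\qquad(y\in Y).
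\end{equation}
It acts faithfully on its Fock module \cite{Pim}, and $Y$ together with the $s_j=\ell_j+\ell_j^*$ generates $Y*\cS$, see \cite[Chapter 4]{BO}. Thus a representation of $Y$, together with operators satisfying \eqref{eq:toep}, defines a representation of $Y*\cS$. The same holds for one isometry and $Y*C^*(s_1)$. If $i,j>m$, then \eqref{eq:toep} remains true for $y\in Y*\cS_{\leq m}$.

\item[Ultrapowers.]
We write $C_\omega$ for the norm ultrapower along a free ultrafilter on $\mathbb N$, and $\tau$ for its limit trace. By Kirchberg's $\veps$-test \cite[Lemma A.1]{Kir}, countably many norm conditions that can be met approximately by bounded elements of $C_\omega$ can be met exactly.

\item[The Jiang--Su algebra.]
The algebra $\cZ$ has a unique trace and contains a Haar unitary, and the two factor embeddings $\cZ\to\cZ\otimes\cZ$ are approximately unitarily equivalent \cite{JS}. By Robert's theorem \cite[Theorem 1.0.1 and Section 6.3]{Rob}, an embedding $\cZ\to\cS$ exists and is unique up to approximate unitary equivalence.

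\item[Classification.]
A \emph{model} is a separable unital simple nuclear $\cZ$-stable C$^*$-algebra with a unique trace that satisfies the UCT. Let $A$ be a nuclear tracial algebra satisfying the UCT. We use the following facts.
\begin{itemize}
\item[(C1)] Every quadruple $(G_0,u,\rho,G_1)$, with $G_0,G_1$ countable abelian groups and $\rho\colon G_0\to\mathbb R$ a homomorphism with $\rho(u)=1$, is the invariant of a model \cite{Ell}. Every isomorphism between the invariants of two models is induced by an isomorphism of the models \cite{CGSTW}.
\item[(C2)] If $E$ is a model, every morphism $\Ell(A)\to\Ell(E)$ is induced by an embedding \cite[Theorems 3.9 and 9.3]{CGSTW}.
\item[(C3)] Let $B$ be separable, unital, simple, exact and $\cZ$-stable, with a unique trace. Every morphism of total invariants $\underline KT_u(A)\to\underline KT_u(B)$ that pulls this trace back to $\tau$ is induced by an embedding, unique up to approximate unitary equivalence \cite[Theorem 9.3]{CGSTW}.
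\end{itemize}
The functor $\underline KT_u$ combines total K-theory, Hausdorffised unitary algebraic $K_1$ and traces. Inner automorphisms act trivially on it. By the five lemma, a homomorphism between algebras with unique trace that is an isomorphism on $K_*$ is an isomorphism on $\underline KT_u$.

\item[Isomorphisms from automorphisms.]
We use two results of Shlyakhtenko \cite[Proposition 1.2 and Lemma 5.1]{Shl}. The first is an Elliott intertwining argument.
\begin{itemize}
\item[(S1)] Let $D\subset C$ be tracial algebras. Suppose that for all finite $F\subset D$ and $G\subset C$ and all $\veps>0$, some trace-preserving automorphism $\gamma$ of $C$ moves the elements of $F$ by less than $\veps$ and maps $G$ to within $\veps$ of $D$. Then $D\cong C$.
\item[(S2)] If $u,v$ are free Haar unitaries, there is a unitary $U\in C^*(u,v)*\cS$ such that $UuU^*$ and $v$ are free and generate $C^*(u,v)*\cS$.
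\end{itemize}

\item[Universal quantum groups.]
Let $(v_{ij})$ be the fundamental corepresentation of $\rO_n^+$, and let $z$ generate $C(\TT)$. By \cite[Th\'eor\`eme 1]{Ban}, $C_r(\rU_n^+)$ is the subalgebra of $C(\TT)*C_r(\rO_n^+)$ generated by the elements $zv_{ij}$. For $n=2$ the same holds with $\mathrm{SU}(2)$ in place of $\rO_2^+$.
\end{description}

\section{Automorphisms that translate a Haar unitary}

A free generator $w$ can be replaced by $yw$, for any unitary $y$ in the complementary free factor. In this section we show that this remains approximately possible when $w$ only lies inside a free factor. The flow in the proof is of the kind introduced in \cite{OAI}.

\begin{lemma}\label{lem:translate}
Let $Y_0\subset Y$ and $A$ be tracial algebras, let $w\in A$ be a Haar unitary, and let $y$ lie in the identity component of the unitary group of $Y_0$. There is $\lambda\in\TT$ such that for every $\veps>0$ there is a unitary $U\in Y_0*C^*(w)$ for which $\beta=\id_Y*(\Ad U|_A)$ is an automorphism of $Y*A$ with
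\[
\|\beta(w)-\lambda yw\|<\veps .
\]
The same holds with $wy$ in place of $yw$.
\end{lemma}

\begin{proof}
The last assertion follows by applying the first to $w^*$ and $y^*$. Automorphisms of the stated form are closed under composition, and $y$ is a scalar multiple of a product of exponentials $e^{ib}$ with $b=b^*\in Y_0$ and $\tau(b)=0$. So assume that $y=e^{ib}$, and take $\lambda=1$.

The algebras $Y_g=w^gYw^{-g}$, $g\in\ZZ$, are free. Put $b_j=w^jbw^{-j}$ and
\[
H=\sum_{j=0}^{n-1}\Big(1-\frac jn\Big)b_j,\qquad c=\frac1n\sum_{j=1}^nb_j .
\]
Then $[H,w]=(b-c)w$, and Voiculescu's inequality for sums of free centred elements gives $\|c\|\leq3\|b\|/\sqrt n$. On the $*$-algebra generated by $Y$ and $w$, define a derivation by $\partial|_Y=0$ and $\partial w=i[H,w]$.

We claim that $\tau\circ\partial=0$. Let $\mathcal Y$ be the $*$-algebra generated by the $Y_g$. Since $\partial(w^g)=i(H-w^gHw^{-g})w^g$, the derivation preserves each space $\mathcal Yw^g$, and $\tau$ vanishes on this space if $g\neq0$. On $\mathcal Y$, the derivation $\partial$ is a locally finite linear combination of the derivations that act as $i[b_j,\cdot\,]$ on one $Y_g$ and vanish on the others. Each of these generates a group of trace-preserving automorphisms, which conjugates $Y_g$ by $e^{itb_j}$ and fixes the other free factors. This proves the claim.

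Let $H(x)$ denote $H$ with $w$ replaced by a unitary $x$. The equation
\[
\dot U_t=iH(U_twU_t^*)\,U_t,\qquad U_0=1,
\]
is polynomial in $U_t$ and $U_t^*$, and it preserves unitarity. So it has a global real analytic solution in $C^*(b,w)$. Let $\beta_t$ be the $*$-homomorphism that fixes $Y$ and sends $w$ to $w_t=U_twU_t^*$. Then $\frac d{dt}\beta_t=\beta_t\circ\partial$. By the claim, the analytic function $t\mapsto\tau(\beta_t(x))$ has all derivatives zero at $t=0$. Hence $\beta_t$ preserves $\tau$ and extends to $R=Y*C^*(w)$. Uniqueness for the equation $\dot w_t=i[H(w_t),w_t]$ gives $\beta_s\beta_t=\beta_{s+t}$, so each $\beta_t$ is an automorphism of $R$. From $\dot w_t=i(b-\beta_t(c))w_t$ we obtain $\|w_1-e^{ib}w\|\leq\|c\|$, which is less than $\veps$ for large $n$.

Put $U=U_1$. By \eqref{eq:trans}, $A$ and $R$ are free over $C^*(w)$. As $U\in R$, the algebras $UAU^*$ and $R$ are free over $C^*(w_1)$. Since $w_1$ is free from $Y$, \eqref{eq:trans} shows that $UAU^*$ is free from $Y$. These two algebras generate $R$, which contains $U$, so they generate $Y*A$.
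\end{proof}

\section{Central copies of the Jiang--Su algebra}

In this section we construct copies of $\cZ$ that commute with a given nuclear subalgebra of an ultrapower, and study their commutants. Such copies are familiar from the work of Matui and Sato \cite{MS}. We obtain them from the Toeplitz relations, which Ozawa \cite{Oza} used in a similar way to embed free products into ultrapowers.

For a tracial algebra $N$, consider finite sums $\xi=\sum_ra_r\otimes\delta_{j(r)}\otimes b_r$ with $a_r,b_r\in N$, where $(\delta_j)$ is a basis of $\CC^{(\mathbb N)}$. Put
\[
\xi^\dagger=\sum_rb_r^*\otimes\delta_{j(r)}\otimes a_r^*,\qquad
\eta_\xi(a)=\sum_{j(r)=j(t)}\tau(a_r^*aa_t)\,b_r^*b_t\quad(a\in N).
\]

\begin{lemma}\label{lem:vectors}
If $N$ is nuclear, there are $\xi_n=\xi_n^\dagger$ with $\|\eta_{\xi_n}(a)-a\|\to0$ for all $a\in N$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the set of maps $\eta_\xi+\eta_{\xi^\dagger}$. The maps associated with vectors on disjoint sets of indices $j$ add up, so $\mathcal K$ is a convex cone. If $\xi_1,\xi_2$ are disjointly supported copies of $\xi$, then $\xi'=2^{-1/2}(\xi_1+\xi_1^\dagger+i\xi_2-i\xi_2^\dagger)$ satisfies $\xi'=\xi'^\dagger$ and $\eta_{\xi'}=\eta_\xi+\eta_{\xi^\dagger}$. By the Hahn--Banach theorem it therefore suffices to show that $\id_N$ lies in the closure $\overline{\mathcal K}$ of $\mathcal K$ for pointwise weak$^*$ convergence of maps $N\to N^{**}$. By Kaplansky's density theorem, $\overline{\mathcal K}$ contains the maps defined by vectors with coefficients in $N^{**}$. Let $e\in N^{**}$ be the support of $\tau$, a central projection.

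For a finite-dimensional unital subalgebra of $eN^{**}$ with matrix units $e^j_{rt}$, the vector
\[
\xi=\sum_{j,r}\tau(e^j_{11})^{-1/2}\,e^j_{r1}\otimes\delta_j\otimes e^j_{1r}
\]
satisfies $\xi=\xi^\dagger$, and $\eta_\xi(a)$ is the conditional expectation of $ea$ onto that subalgebra. Since $eN^{**}$ is hyperfinite, the map $a\mapsto ea$ lies in $\overline{\mathcal K}$.

Completely positive maps $N\to M_d$ correspond to positive functionals on $M_d(N)$. As $\tau$ is faithful, each is a pointwise limit of sums of maps $a\mapsto(\tau(a_r^*aa_t))_{r,t}$. Each completely positive map $M_d\to N$ is a sum of maps $(x_{rt})\mapsto\sum x_{rt}b_r^*b_t$. By nuclearity, $\id_N$ is thus a pointwise limit of maps $\eta_\xi$. Replacing every $b_r$ by $(1-e)b_r$ turns $\eta_\xi$ into $(1-e)\eta_\xi$ and $\eta_{\xi^\dagger}$ into $0$. So $a\mapsto(1-e)a$ lies in $\overline{\mathcal K}$ as well.
\end{proof}

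For the rest of this section, let $Y^0\subset Y$ be tracial algebras, possibly equal, and put
\[
D=Y^0*\cS\ \subset\ C=Y*\cS\ \subset\ \cT=\cT_Y .
\]
A subalgebra of $C_\omega$ is \emph{admissible} if it is separable and nuclear and $\tau$ is faithful on it. Let $\zeta\colon\cZ\to C_\omega$ be an embedding, and write $\zeta'$ for the commutant of its range. Since $\cZ$ has a unique trace,
\begin{equation}\label{eq:product}
\tau(x\zeta(a))=\tau(x)\tau(a)\qquad(x\in C_\omega\cap\zeta',\ a\in\cZ).
\end{equation}
In particular, an admissible subalgebra of $\zeta'$ and $\zeta(\cZ)$ together generate an admissible subalgebra.

\begin{lemma}\label{lem:isometries}
Let $N_1,N_2,\dots\subset D_\omega$ be admissible. There are isometries $L_i\in\cT_\omega\cap N_i'$ with orthogonal ranges such that $L_i+L_i^*\in D_\omega$. If all $N_i$ equal $\zeta(\cZ)$ and $B\subset C_\omega\cap\zeta'$ is separable, we can also arrange that $L_i^*bL_j=\delta_{ij}\tau(b)1$ for $b\in B$.
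\end{lemma}

\begin{proof}
Let $\mathcal B\subset C_\omega$ be a separable subalgebra containing $B$ and all $N_i$. For a suitable sequence $m(n)$, the elements of $\mathcal B$ have representatives with $n$-th term in $Y*\cS_{\leq m(n)}$. The isometries $\tilde\ell_j=(\ell_{m(n)+j})_n$ then satisfy \eqref{eq:toep} on $\mathcal B$, and $\tilde\ell_j+\tilde\ell_j^*\in D_\omega$.

For a vector $\xi=\xi^\dagger$ over $N_i$ put $L=\sum_ra_r\tilde\ell_{j(r)}b_r$. Then $L^*aL=\eta_\xi(a)$ for $a\in N_i$, and
\[
L+L^*=\sum_ra_r(\tilde\ell_{j(r)}+\tilde\ell_{j(r)}^*)b_r\in D_\omega .
\]
In the situation of the last assertion, \eqref{eq:product} gives $L^*bL=\tau(b)\eta_\xi(1)$. Use disjoint sets of indices for different $i$, so that $L_i^*\mathcal BL_j=0$ for $i\neq j$. Lemma~\ref{lem:vectors} and the $\veps$-test now give $L_i$ with all the required relations and with $L_i^*aL_i=a$ for $a\in N_i$. This identity implies $(aL_i-L_ia)^*(aL_i-L_ia)=0$.
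\end{proof}

\begin{lemma}\label{lem:Z}
Let $N\subset D_\omega$ be admissible.
\begin{itemize}
\item[(i)] There is an embedding $\cZ\to D_\omega\cap N'$.
\item[(ii)] Any two such embeddings are conjugate by a unitary in $D_\omega\cap N'$.
\item[(iii)] Let $\zeta\colon\cZ\to D_\omega$ be an embedding, $B$ a tracial algebra, and $\pi\colon B\to C_\omega\cap\zeta'$ trace-preserving. Then $\pi$ and $\zeta$ extend to a homomorphism $\theta\colon(B*\cS)\otimes\cZ\to C_\omega$ with $\theta(\cS)\subset D_\omega$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), apply Lemma~\ref{lem:isometries} with $N_i=N$. The assignment $s_i\mapsto L_i+L_i^*$ defines a homomorphism $\cS\to D_\omega\cap N'$, and $\cZ$ embeds into $\cS$. For (iii), apply the last assertion of that lemma and put $\theta(s_i)=L_i+L_i^*$.

For (ii), let $\zeta_1,\zeta_2$ be given. Apply Lemma~\ref{lem:isometries} with $N_i$ alternating between $C^*(N,\zeta_1(\cZ))$ and $C^*(N,\zeta_2(\cZ))$. This gives a homomorphism $\sigma\colon\cS*\cS\to D_\omega\cap N'$ under which the $j$-th free factor commutes with $\zeta_j$. Let $\iota_j$ embed $\cZ$ into the $j$-th factor. As $\zeta_j$ and $\sigma\iota_j$ have commuting ranges, they are approximately unitarily equivalent in $D_\omega\cap N'$. So are $\sigma\iota_1$ and $\sigma\iota_2$, by Robert's theorem. The $\veps$-test completes the proof.
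\end{proof}

The next two lemmas allow us to adjoin a unitary from $\zeta'$ to a free product without creating a class in $K_1$.

\begin{lemma}\label{lem:log}
Assume that $K_1(C)=0$, and let $z\in C_\omega\cap\zeta'$ be a Haar unitary. Then $z=\lambda e^{ik}$ for some $\lambda\in\TT$ and some uniform $k\in C_\omega\cap\zeta'$.
\end{lemma}

\begin{proof}
The unitary group of $C$ is connected. So we can represent $z$ by unitaries $z_n$ in the identity component of the unitary group of $Y*\cS_{\leq m(n)}$. Let $x_n$ be a uniform generator of $C^*(s_{m(n)+1})$, and put $x=(x_n)_n$. By Lemma~\ref{lem:translate}, $e^{ix_n}z_n$ is within $1/n$ of a scalar multiple of a unitary conjugate of $e^{ix_n}$. Hence, up to a scalar, $e^{ix}z$ is conjugate to $e^{ix}$ in $C_\omega$.

The isometry $(\ell_{m(n)+1})_n$ satisfies \eqref{eq:toep} on $C^*(z)$, so there is a homomorphism $C^*(x)*C^*(z)\to C_\omega$. Apply Lemma~\ref{lem:translate} in this free product, with $z$ as the Haar unitary. Up to a scalar, $e^{ix}z$ is a limit of conjugates of $z$, and hence is conjugate to $z$ by the $\veps$-test. Thus $z=\lambda e^{ik}$ with $k\in C_\omega$ uniform.

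By Lemma~\ref{lem:Z}(i), some embedding $\zeta_1\colon\cZ\to C_\omega$ commutes with $k$. Both $\zeta$ and $\zeta_1$ commute with $z$. By Lemma~\ref{lem:Z}(ii), some unitary $u$ commuting with $z$ conjugates $\zeta_1$ to $\zeta$. Replace $k$ by $uku^*$.
\end{proof}

\begin{lemma}\label{lem:generic}
Assume that $K_1(C)=0$ and $\zeta(\cZ)\subset D_\omega$. Let $E$ be a tracial algebra containing a Haar unitary, let $\pi\colon E\to C_\omega\cap\zeta'$ be trace-preserving, and let $h\in C_\omega\cap\zeta'$ be unitary. Let $k$ be a uniform element. Then $\pi$ extends to a trace-preserving homomorphism
\[
\pi\colon E*C^*(k)\to C_\omega\cap\zeta'
\]
with $\pi(e^{ik})=gh$ for some unitary $g\in D_\omega$.
\end{lemma}

\begin{proof}
Take $L_1,L_2$ from Lemma~\ref{lem:isometries} for $B=C^*(\pi(E),h)$, and put $P_i=L_iL_i^*$. Choose a continuous function $f$ for which $f(s_1)$ is a Haar unitary, and put $g_i=f(L_i+L_i^*)\in D_\omega\cap\zeta'$. Then $(1-P_i)g_i(1-P_i)=0$. Since $P_1P_2=0$, it follows that $(1-P_1)g_1g_2(1-P_2)=0$. Set
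\[
z=g_1g_2h,\qquad P_+=P_1,\qquad P_-=h^*P_2h,\qquad Q=P_++P_- .
\]
The relations for $L_1,L_2$ show that $P_+P_-=0$ and
\begin{equation}\label{eq:ping}
Q\pi(a)Q=\tau(a)Q\qquad(a\in E).
\end{equation}
Moreover, $z$ maps the range of $1-P_-$ into that of $P_+\leq1-P_-$, and hence so do its positive powers. Therefore
\begin{equation}\label{eq:pong}
(1-Q)z^m(1-Q)=0\qquad(m\neq0).
\end{equation}

Let $u\in\pi(E)$ be a Haar unitary. The projections $u^jQu^{-j}$ are orthogonal by \eqref{eq:ping}, and $z^m=Qz^m+(1-Q)z^mQ$ for $m\neq0$ by \eqref{eq:pong}. Hence $\|\frac1n\sum_{j=1}^nu^jz^mu^{-j}\|\leq2/\sqrt n$, so $z$ is Haar. By Lemma~\ref{lem:log}, $z=\lambda e^{ik'}$ with $k'\in C_\omega\cap\zeta'$ uniform. Every real continuous function of $k'$ lies between two continuous functions of $z$ whose traces are arbitrarily close. So \eqref{eq:pong} implies
\[
(1-Q)x(1-Q)=\tau(x)(1-Q)\qquad(x\in C^*(k')).
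\]

Let $s$ be a semicircular generator of $C^*(k')$, and represent $\cT_\omega$ faithfully on a Hilbert space $\mathcal H$. By the last identity, the $s$-invariant subspace $\mathcal H_0$ generated by $(1-Q)\mathcal H$ is $L^2(C^*(s))\otimes(1-Q)\mathcal H$. There $s=\ell+\ell^*$ for an isometry $\ell$ with range $\mathcal H_0\ominus(1-Q)\mathcal H$. On $\mathcal H_0^\perp$ we can write $s=v+v^*$ with $v$ unitary, since $\|s\|\leq2$. Thus $s=L+L^*$ for the isometry $L=\ell\oplus v$, and $LL^*=Q$. Now \eqref{eq:ping} gives $L^*\pi(a)L=\tau(a)1$. So $\pi$ extends to $E*C^*(k)$ by $k\mapsto k'$. The extension preserves $\tau$ because $E*C^*(k)$ has a unique trace. Take $g=\bar\lambda g_1g_2$.
\end{proof}

\section{Classification of reduced free products}

In this section we prove Theorem~\ref{thm:B}. Write $X\sim X'$ if $X*\cS\cong X'*\cS$. This relation is compatible with free products. Let $\cN$ be the class of tracial algebras $X$ with $X\sim E$ for some model $E$. By (C1) and \eqref{eq:K},
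\begin{equation}\label{eq:lift}
\begin{gathered}
\text{for $X,X'\in\cN$, every isomorphism $\Ell(X)\to\Ell(X')$}\\
\text{is induced by an isomorphism $X*\cS\to X'*\cS$.}
\end{gathered}
\end{equation}
We will show that $\cN$ contains the nuclear UCT algebras and is closed under free products. The classification of embeddings enters through the following lemma.

\begin{lemma}\label{lem:psi}
Let $D\subset C$ be exact simple tracial algebras with unique traces, and assume that the inclusion is an isomorphism on $K_*$. Let $E\subset C$ be a model. There is an embedding $\psi\colon E\to D\otimes\cZ$ with the following properties.
\begin{itemize}
\item[(i)] In $C\otimes\cZ$, it is approximately unitarily equivalent to the inclusion of $E$.
\item[(ii)] If $A\subset E$ is nuclear and satisfies the UCT, and $w\in C$ is a unitary with $wAw^*\subset D$, then $\psi|_A$ is approximately unitarily equivalent to $\Ad w|_A$ in $D\otimes\cZ$.
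\end{itemize}
\end{lemma}

\begin{proof}
The inclusion $\iota\colon D\otimes\cZ\to C\otimes\cZ$ is an isomorphism on $\underline KT_u$. Let $j\colon E\to C\otimes\cZ$ be the inclusion. By (C3), some $\psi$ induces $\underline KT_u(\iota)^{-1}\circ\underline KT_u(j)$. In both (i) and (ii) the two maps have the same total invariant, so (C3) applies again.
\end{proof}

\begin{proposition}\label{prop:one}
Every nuclear tracial algebra $A$ satisfying the UCT lies in $\cN$.
\end{proposition}

\begin{proof}
By (C1) and (C2), there is an inclusion $A\subset E$ into a model that is an isomorphism on $K_*$. Put $D=A*\cS\subset C=E*\cS$. By Lemma~\ref{lem:Z}(i), there are embeddings $\zeta\colon\cZ\to D_\omega\cap A'$ and $\zeta_E\colon\cZ\to C_\omega\cap E'$. By Lemma~\ref{lem:Z}(ii), some unitary $u\in C_\omega\cap A'$ conjugates $\zeta_E$ to $\zeta$. Lemma~\ref{lem:Z}(iii), applied to $\Ad u|_E$, gives
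\[
\theta\colon C\otimes\cZ\to C_\omega,\qquad\theta|_E=\Ad u,\qquad\theta(D\otimes\cZ)\subset D_\omega .
\]

Fix finite sets $F\subset A$ and $G\subset E$. Below, $\approx$ means equality up to an arbitrarily small prescribed error in norm. Take $\psi$ from Lemma~\ref{lem:psi}. After conjugating it in $D\otimes\cZ$, we have $\psi(a)\approx a$ on $F$. Choose a unitary $v\in C\otimes\cZ$ with $vev^*\approx\psi(e)$ for $e\in F\cup G$. Then $U=\theta(v)u$ satisfies $UeU^*\approx\theta(\psi(e))\in D_\omega$ for these $e$, and $UaU^*\approx a$ on $F$. Passing to a representative, we obtain a unitary $U\in C$ that almost commutes with $F$ and conjugates $G$ almost into $D$.

The same argument works with $\cS_{>m}$ in place of $\cS$. The automorphism $(\Ad U)*\id$ of $C=(E*\cS_{>m})*\cS_{\leq m}$ then almost fixes $F\cup\{s_1,\dots,s_m\}$ and maps $G$ almost into $D$. Since $F$, $G$ and $m$ are arbitrary, approximation by polynomials verifies the hypothesis of (S1). Hence $D\cong C$.
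\end{proof}

\begin{proposition}\label{prop:two}
Let $A_1,A_2$ be nuclear tracial algebras satisfying the UCT, with trivial $K_1$. Then $A_1*A_2\in\cN$.
\end{proposition}

\begin{proof}
Let $E$ be a model with the invariant of $A_1*A_2$. Choose inclusions $A_i\subset E$ that induce the canonical maps on $K_0$. Let $k$ be uniform, put $w=e^{ik}$, and set
\[
Y^0=A_1*wA_2w^*\ \subset\ Y=E*C^*(k),\qquad D=Y^0*\cS\ \subset\ C=Y*\cS .
\]
By \eqref{eq:K}, the inclusion $D\subset C$ is an isomorphism on $K_*$, and $K_1(C)=0$. Since $C\cong E*\cS$, it suffices to prove that $D\cong C$.

\emph{Step 1: a homomorphism $\theta\colon C\otimes\cZ\to C_\omega$.}
By Lemma~\ref{lem:Z}(i), there are embeddings $\zeta$, $\zeta_2$, $\zeta_E$ of $\cZ$ into
\[
D_\omega\cap A_1',\qquad D_\omega\cap(wA_2w^*)',\qquad C_\omega\cap E',
\]
respectively. By Lemma~\ref{lem:Z}(ii), there are unitaries $u_1\in C_\omega\cap A_1'$, $u_2\in D_\omega$ and $u_3\in C_\omega\cap(wA_2w^*)'$ with
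\[
u_1\zeta_Eu_1^*=\zeta,\qquad u_2\zeta_2u_2^*=\zeta,\qquad u_3w\,\zeta_E\,w^*u_3^*=\zeta_2 .
\]
Both $\pi=\Ad u_1|_E$ and $h=u_2u_3wu_1^*$ commute with $\zeta$. Lemma~\ref{lem:generic} extends $\pi$ to $Y$, with $\pi(w)=gh$ for a unitary $g\in D_\omega$. Lemma~\ref{lem:Z}(iii) extends it further to $\theta\colon C\otimes\cZ\to C_\omega$. With $y_0=gu_2\in D_\omega$, we have
\[
\theta(a)=a\quad(a\in A_1),\qquad\theta(waw^*)=y_0\,waw^*\,y_0^*\quad(a\in A_2).
\]
In particular, $\theta(D\otimes\cZ)\subset D_\omega$.

\emph{Step 2: conjugating $E$ almost into $D$.}
Fix finite sets $F_i\subset A_i$ and $G\subset E$, and take $\psi$ from Lemma~\ref{lem:psi}. We may assume that $\psi(a)\approx a$ on $F_1$. Choose unitaries $v\in C\otimes\cZ$ and $v_2\in D\otimes\cZ$ such that $vev^*\approx\psi(e)$ on $F_1\cup F_2\cup G$ and $\psi(a)\approx v_2waw^*v_2^*$ on $F_2$. Representatives of $\theta(v)u_1$ and $\theta(v_2)y_0$ give unitaries $U\in C$ and $y\in D$ such that $UGU^*$ almost lies in $D$ and
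\begin{equation}\label{eq:Uy}
UaU^*\approx a\quad(a\in F_1),\qquad UaU^*\approx y\,waw^*\,y^*\quad(a\in F_2).
\end{equation}

\emph{Step 3: the automorphisms.}
Fix $m$, and apply Steps 1 and 2 with $\cS_{>m+1}$ in place of $\cS$. Thus $U\in C_0=Y*\cS_{>m+1}$ and $y\in D_0=Y^0*\cS_{>m+1}$. Let $k'$ be a uniform generator of $C^*(s_{m+1})$, and put $w'=e^{ik'}$. Then $C=C_0*C^*(k')*\cS_{\leq m}$. We define three automorphisms of $C$, all fixing $\cS_{\leq m}$.
\begin{itemize}
\item $\sigma$ exchanges $k$ and $k'$, and fixes $E$ and $\cS_{>m+1}$.
\item $\alpha$ is $\Ad U$ on $C_0$, and fixes $k'$.
\item $\beta$ fixes $C_0$ and satisfies $\beta(w')\approx\lambda w'y^*$ for some $\lambda\in\TT$, as well as $\beta(k')\in D$.
\end{itemize}
The last one exists by Lemma~\ref{lem:translate}, because the unitary group of $D_0$ is connected. The composition $\gamma_1=\beta\alpha\sigma$ equals $\Ad U$ on $E$ and maps $k$ into $D$. By \eqref{eq:Uy},
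\[
\gamma_1(waw^*)=\beta(w')\,UaU^*\,\beta(w')^*\approx w'\,waw^*\,w'^*\qquad(a\in F_2).
\]

Let $\kappa$ be the automorphism of $D$ that conjugates $wA_2w^*$ by $w'^*$ and fixes $A_1$ and $\cS$. By Lemma~\ref{lem:translate}, there are automorphisms $\gamma_2$ of $C$ that fix $E*\cS$ and send $w$ arbitrarily close to a scalar multiple of $w'^*w$. Their restrictions to $D$ approximate $\kappa$ pointwise. For a good enough choice of $\gamma_2$, the automorphism $\gamma_2\gamma_1$ therefore almost fixes $F_1$, $wF_2w^*$ and $s_1,\dots,s_m$, and maps $G\cup\{k\}$ almost into $D$. Approximation by polynomials and (S1) give $D\cong C$.
\end{proof}

The following construction will remove the assumption on $K_1$, and it also describes $\rU_n^+$. Let $X$ be a tracial algebra with a projection $p$ of trace $1/2$. Identify $\CC p+\CC(1-p)$ with the diagonal $\CC^2\subset M_2$, so that $p=e_{11}$, and define the tracial algebra $X^\sharp$ by
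\[
X*_{\CC^2}M_2=M_2(X^\sharp).
\]
For example, $\diag(A_1,A_2)$ and $M_2$ are free over $\CC^2$ in $M_2(A_1*A_2)$. Hence $(A_1\oplus A_2)^\sharp=A_1*A_2$ for $p=1\oplus0$.

\begin{lemma}\label{lem:sharp}
Let $(X,p)$ and $(X',p')$ be as above.
\begin{itemize}
\item[(i)] If $X,X'\in\cN$ and some isomorphism $\Ell(X)\to\Ell(X')$ sends $[p]$ to $[p']$, then $X^\sharp\sim X'^\sharp$.
\item[(ii)] If $pXp$ and $(1-p)X(1-p)$ contain Haar unitaries, then $X^\sharp*\cS\cong X^\sharp$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:lift} and a unitary conjugation, there is an isomorphism $X*\cS\to X'*\cS$ that sends $p$ to $p'$. By \eqref{eq:trans} and \eqref{eq:matrix},
\[
(X*\cS)*_{\CC^2}M_2=M_2(X^\sharp)*\cS\cong M_2(X^\sharp*\cS).
\]
So $(X*\cS)^\sharp\cong X^\sharp*\cS$, and likewise for $X'$.

(ii) We adapt the argument for free products in \cite[Section 5]{Shl}. By \eqref{eq:trans}, $M_2(X^\sharp*\cS)=X*_{\CC^2}M_2(\cS)$. The given Haar unitaries generate a subalgebra $R=\diag(C^*(u),C^*(v))$ of $X$, where $u,v\in X^\sharp$ are free Haar unitaries. The algebra generated by $R$ and $M_2(\cS)$ is $R_1=M_2(C^*(u,v)*\cS)$, and it is free from $X$ over $R$. Take $U$ from (S2), and let $N\cong M_2$ be generated by $U^*e_{12}$. Conjugating by $\diag(U,1)$, we see that $R$ and $N$ are free over $\CC^2$ and generate $R_1$. By \eqref{eq:trans}, $X$ and $N$ are free over $\CC^2$, and they generate $M_2(X^\sharp*\cS)$. Now compress by $p$.
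\end{proof}

\begin{proposition}\label{prop:closed}
The class $\cN$ is closed under finite free products. Moreover, $X\in\cN$ if and only if $M_n(X)\in\cN$.
\end{proposition}

\begin{proof}
Let $A$ and $B$ be models with $K_0(B)=\ZZ[1]$, and let $E$ be a model with the invariant of $A*B$. Then $A\oplus B$ and $E\oplus\CC$ have isomorphic invariants, by an isomorphism that matches the units of the summands. Proposition~\ref{prop:one} and Lemma~\ref{lem:sharp}(i) give
\begin{equation}\label{eq:split}
A*B=(A\oplus B)^\sharp\sim(E\oplus\CC)^\sharp=E .
\end{equation}
Consequently every $X\in\cN$ satisfies $X\sim A*B$ for models $A,B$ with $K_1(A)=0$ and $K_0(B)=\ZZ[1]$. For $X_1,X_2\in\cN$ we get $X_1*X_2\sim A_1*A_2*B_1*B_2$. This lies in $\cN$, by Proposition~\ref{prop:two} and two applications of \eqref{eq:split}.

If $X\sim E$, then $M_n(X)\sim M_n(E)$ by \eqref{eq:matrix}. Conversely, assume that $M_n(X)\in\cN$, and let $E$ be a model with the invariant of $X$. By \eqref{eq:lift} and \eqref{eq:matrix}, there is an isomorphism $M_n(X*\cS)\to M_n(E*\cS)$ that preserves $[e_{11}]$. After a unitary conjugation it preserves $e_{11}$, so $X\sim E$.
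\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Each of $X$ and $X'$ is a free product of two algebras containing Haar unitaries. So both have a unique trace, and $X\cong X'$ implies $\Ell(X)\cong\Ell(X')$. Conversely, assume that the invariants are isomorphic. Propositions~\ref{prop:one} and~\ref{prop:closed} show that $X,X'\in\cN$. By \eqref{eq:lift} and Lemma~\ref{lem:sharp}(ii),
\[
X\cong X*\cS\cong X'*\cS\cong X' .\qedhere
\]
\end{proof}

\section{Applications to universal quantum groups and free groups}

In this section we prove the remaining results of the introduction. Let $Y=Y_0\oplus Y_1$ be a $\ZZ_2$-graded tracial algebra with $\tau(Y_1)=0$, and put
\[
\widetilde Y=\begin{pmatrix}Y_0&Y_1\\Y_1&Y_0\end{pmatrix}\subset M_2(Y),\qquad p=e_{11}.
\]
Let $z$ generate $C(\TT)$. In $M_2(C(\TT)*Y)$, the algebra $\widetilde Y$ is free over $\CC^2$ from the copy of $M_2$ generated by $ze_{12}$. Indeed, the elements of either algebra that are centred over $\CC^2$ have entries of trace zero. Therefore
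\begin{equation}\label{eq:complex}
\widetilde Y^\sharp=C^*(Y_0,\ zY_1,\ zY_0z^*)\subset C(\TT)*Y .
\end{equation}

Take $Y=C_r(\rO_n^+)$, or $Y=C(\mathrm{SU}(2))$ if $n=2$, with the grading in which the generators $v_{ij}$ are odd. Then \eqref{eq:complex} is generated by the $zv_{ij}$, so $\widetilde Y^\sharp=C_r(\rU_n^+)$. The character $\sum_iv_{ii}$ is semicircular, so a continuous function of its square is a Haar unitary in $Y_0$. Lemma~\ref{lem:sharp}(ii) gives
\begin{equation}\label{eq:absorb}
C_r(\rU_n^+)*\cS\cong C_r(\rU_n^+)\qquad(n\geq2).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $Y=C(\mathrm{SU}(2))$. Then $\widetilde Y$ is the algebra of endomorphisms of the bundle $\CC\oplus\mathcal L$ over $\mathbb{RP}^3$, where $\mathcal L$ is the complexified tautological line bundle. It is of type I, so it lies in $\cN$ by Proposition~\ref{prop:one}. The K-theory of $\mathbb{RP}^3$ \cite[Section 2.7]{Ati} gives
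\begin{equation}\label{eq:RP}
K_0(\widetilde Y)=\frac{\ZZ[p]\oplus\ZZ[1-p]}{\ZZ\,(2[p]-2[1-p])},\qquad K_1(\widetilde Y)=\ZZ .
\end{equation}

We compare $Y$ with a free algebra. Let $t$ be a Haar unitary, and define $T$ by $M_2(T)=M_2*C^*(t)$. Grade $T$ by $t\mapsto-t$. The algebra $M_2(T)$ is the crossed product by $\ZZ$ of the free product of the conjugates $t^jM_2t^{-j}$. Hence its even part is
\[
V=M_2*tM_2t^**C^*(t^2).
\]
Conjugation by $\diag(1,t)$ identifies $M_2\otimes\widetilde T$ with $M_2(V)$. It takes the classes of $p$ and $1-p$ in $K_0(\widetilde T)$ to those of $e_{11}$ and $te_{11}t^*$ in $K_0(V)$. By Propositions~\ref{prop:one} and~\ref{prop:closed}, $\widetilde T\in\cN$. By \eqref{eq:K}, its K-theory is also given by \eqref{eq:RP}. Lemma~\ref{lem:sharp}(i) now shows that
\[
C_r(\rU_2^+)=\widetilde Y^\sharp\sim\widetilde T^\sharp .
\]

It remains to identify $\widetilde T^\sharp$. By \eqref{eq:complex} and \eqref{eq:trans}, $M_2(\widetilde T^\sharp)$ is the subalgebra of
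\[
M_2(C(\TT)*T)=(M_2\otimes C^*(z))*C^*(t)
\]
generated by $V$, $ztV$ and $zVz^*$. Put $a=zt$ and $b=zt^{-1}$. Then $tM_2t^*=b^*M_2b$, $t^2=b^*a$ and $zVz^*=aVa^*$. So this subalgebra is generated by $M_2$, $a$ and $b$.

Consider a word $m_0x_1m_1\cdots x_dm_d$ with $d\geq1$, $x_i\in\{a^{\pm1},b^{\pm1}\}$ and $m_i\in M_2$, where $\tau(m_i)=0$ whenever $x_{i+1}=x_i^{-1}$. Rewrite it in terms of $t^{\pm1}$. Between two consecutive letters with opposite exponents stands either $m_iz^{\pm1}$ or an $m_i$ of trace zero. So the word has trace zero. This means that $a$ and $b$ are Haar unitaries and that $M_2$, $a$, $b$ are free. Thus
\[
M_2(\widetilde T^\sharp)\cong M_2*C(\TT)*C(\TT).
\]
By Proposition~\ref{prop:closed}, $\widetilde T^\sharp\in\cN$. By \eqref{eq:K}, its invariant is $(\ZZ,1,\id,\ZZ^2)$, which is the invariant of $C_r^*(\FF_2)=C(\TT)*C(\TT)$. Combining \eqref{eq:absorb}, \eqref{eq:lift} and (S2), we conclude that
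\[
C_r(\rU_2^+)\cong C_r(\rU_2^+)*\cS\cong C_r^*(\FF_2)*\cS\cong C_r^*(\FF_2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
The algebra $C^*(\mathrm{BS}(1,2))=C^*(\ZZ[\frac12])\rtimes\ZZ$ is nuclear, satisfies the UCT and contains a Haar unitary. We have $K_0(C^*(\ZZ[\frac12]))=\ZZ[1]$ and $K_1(C^*(\ZZ[\frac12]))=\ZZ[\frac12]$, and the generator of $\ZZ$ acts on the latter by multiplication by $2$. The Pimsner--Voiculescu sequence shows that $C^*(\mathrm{BS}(1,2))$ has the invariant of $C(\TT)$. Apply \eqref{eq:K} and Theorem~\ref{thm:B}. The group $\mathrm{BS}(1,2)*\FF_{n-1}$ is not free, as it has a non-cyclic solvable subgroup.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
Let $\Lambda$ be McLain's group of finitary upper unitriangular rational matrices indexed by the ordered set $\QQ$. It is infinite, torsion-free and locally nilpotent. Such groups are known to be acyclic, see \cite{Ber}, and we include a short argument.

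For a finite set $I\subset\QQ$, the $d$-th integral homology of the corresponding subgroup, $d\geq1$, is that of its rational Lie algebra \cite{Pic}. By Kostant's theorem \cite{Kos}, each of its weights is the sum of the roots inverted by a permutation of length $d$. Such a weight involves at least one and at most $d$ simple roots. After inserting $d$ new points into every gap of $I$, it involves more than $d$ simple roots, and so it does not occur in degree $d$ for the larger set. Thus every homology class dies in the union.

By \cite{HK,Tu}, $C^*(\Lambda)$ satisfies the UCT and has the K-theory of $\CC$. Proposition~\ref{prop:one} and \eqref{eq:lift} give $C^*(\Lambda)*\cS\cong\cS$. Let $\hat\GG$ be the free product of $\hat\rU_n^+$ and $b-1$ copies of $\Lambda$. By \eqref{eq:absorb},
\[
C_r(\GG)\cong C_r(\rU_n^+)*\cS*C^*(\Lambda)^{*(b-1)}\cong C_r(\rU_n^+)*\cS\cong C_r(\rU_n^+).
\]
All $\ell^2$-Betti numbers of the infinite amenable group $\Lambda$ vanish. The value $\beta_1^{(2)}(\hat\rU_n^+)=1$ and the free product formula of \cite{BKR} give $\beta_1^{(2)}(\hat\GG)=b$. For $n=2$, Theorem~\ref{thm:A} allows us to replace $\hat\rU_2^+$ by $\FF_2$.
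\end{proof}

\end{document}
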